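\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\renewcommand{\SS}{\mathcal{S}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\CF}{\mathfrak{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1 \rangle}
\newcommand{\td}[1]{\widetilde{#1}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\DIV}{div}
\newcommand{\rrm}{r_{\Rm}}

\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Claim}[equation]{Claim}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\numberwithin{equation}{section}

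\title[The codimension four theorem for Ricci flows]{A short proof of the codimension four theorem for non-collapsed limits of Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of Bamler's theorem that a non-collapsed limit of Ricci flows is smooth outside a set of parabolic Minkowski codimension four, and that all of its tangent flows are shrinking solitons. We also prove the corresponding covering estimate for smooth flows. The main new tool is a two-sided comparison between the averaged Jacobian of a solution of the heat equation and the determinant of its averaged Gram matrix. Singular limit spaces appear only after the dimension estimate is complete.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\part{Introduction and preliminary discussion}

\section{Introduction}

\subsection{Opening}
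Every sequence of pointed Ricci flows of a fixed dimension subconverges, in a weak sense, to a metric flow \cite{Bam23}. Bamler \cite{Bam20b} proved that a non-collapsed limit is a smooth Ricci flow outside a set of parabolic codimension $4$, and that its tangent flows are gradient shrinking solitons, which may again be singular in codimension $4$. This theorem underlies much of the singularity analysis of the flow above dimension three. Its proof occupies most of a very long paper.

We give a short proof. It rests on the two papers that precede the original one: the heat kernel estimates of \cite{Bam20a} and, for the final passage to the limit, the compactness theory of \cite{Bam23}. No result of \cite{Bam20b}, or of a paper depending on it, is used as an input.

\subsection{Historical context}
The model for the theorem is the theory of Einstein limits due to Cheeger, Colding and Naber \cite{CC96,CN13,CN15}. Fang and Li \cite{FL25a,FL25b} have extended Bamler's theory to spacetime Gromov--Hausdorff limits; they derive the codimension bound from his. We know of no other proof of this bound.

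Several ideas below are borrowed. Counting the scales at which a monotone quantity is not pinched comes from \cite{CN13}. Charging bad balls to the Laplacian of a Jacobian, and then blowing up along a good level set, comes from \cite{CN15}; it was adapted to Ricci flow in \cite{Bam20b}. From \cite{Bam20b} we also take the reduction to two $\eps$-regularity statements, the control of the heat kernel along a level set by a Sobolev inequality, and the use of the orientation cover. The cutoff argument of Lemma~\ref{Lem_length} is the one used there, following \cite{CW20}. Replacing a soliton potential by a solution of the heat equation is due to Hallgren and Jian \cite{HJ22}. Cone splitting from entropy pinching is developed further in \cite{FL25b}, and we use the spacetime distance of \cite{FL25a}. He and Yan \cite{HY26} computed the time derivative of the pointed Nash entropy in order to reprove backward pseudolocality; Proposition~\ref{Prop_invariance} extends their computation to other vector fields. Lemma~\ref{Lem_Liouville} is a form of frequency monotonicity \cite{Poo96}.

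\subsection{Key difficulties and proof strategy}
Three steps account for most of the length of \cite{Bam20b}, and we replace each of them.

The first is the Transformation Theorem, which keeps a splitting map non-degenerate at small scales and is proved by induction on the number of its components. Let $J$ be the Jacobian of a vector-valued solution of the heat equation, and let $D(\tau)^2$ be the determinant of its Gram matrix averaged against a conjugate heat kernel. We show that
\[ D(\tau)\big(1-C\tau(\log D)'(\tau)\big)\ \le\ \av{J}_\tau\ \le\ D(n\tau). \]
Hence $D$ cannot begin to drop unless $\square J$ carries a definite mass, and nothing more is needed.

The second is the bootstrap through singular limit spaces, in which the codimension is raised from $1$ to $4$ in stages and a structure theory is needed at each stage. We use instead one formula for the variation of the entropy along a vector field. It shows that the smooth limits we need are complete.

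The third is cone splitting, for which \cite{Bam20b} develops exponentially weighted estimates, a distance expansion bound and a passage from weak to strong splitting maps. Here one energy estimate produces exact solutions of the heat equation, one identity shows that their differences split the flow, and one estimate for the overlap of two heat kernels shows that they separate points.

\section{Main results}
Let $(M_i,(g_{i,t})_{t\in(-T_i,0]})$ be Ricci flows on closed manifolds of dimension $n\ge2$, with basepoints $o_i=(x_i,0)$ and $T_i\to T_\infty\in(0,\infty]$. Suppose that the pointed Nash entropy satisfies
\begin{equation}\label{eq_noncollapse}
\NN_{o_i}(\tau_0)\ge-Y_0
\end{equation}
for fixed $\tau_0\in(0,T_\infty)$ and $Y_0<\infty$. Suppose also that the flows $\IF$-converge on compact time-intervals, within a correspondence $\CF$, to $(\XX,(\nu_{x_\infty;t}))$. As in \cite{Bam23}, we take $\XX$ to be a future continuous, $H_n$-concentrated metric flow of full support over $(-T_\infty,0]$. Write $\XX_{<0}=\RR\sqcup\SS$ for its regular and singular parts.

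For a point $z$ at time $t$, the neighborhood $P^*(z;A,-T^-,T^+)$ consists of the points $z'$ with time in $[t-T^-,t+T^+]$ and $d_{W_1}(\nu_{z;t-T^-},\nu_{z';t-T^-})<A$. We omit $T^+$ if it is zero and put $P^*(z;r)=P^*(z;r,-r^2,r^2)$. The bound $\dim_{\mathcal M^*}\SS\le m$ means that, for every $\eta>0$, the part of $\SS$ in any such neighborhood is covered by $O(r^{-m-\eta})$ balls $P^*(\cdot\,;r)$ as $r\to0$. A flow over $(-\infty,0)$ with a distinguished conjugate heat flow is a \emph{metric soliton} if it has a one-parameter group of parabolic dilations preserving that conjugate heat flow and all conjugate heat kernels.

\begin{Theorem}[Bamler]\label{Thm_main}
In this setting the following hold.
\begin{enumerate}[label=(\alph*)]
\item $\dim_{\mathcal M^*}\SS\le n-2$.
\item The convergence is smooth on all of $\RR$.
\item Every tangent flow at every $x\in\XX$ is a metric soliton. Its singular set satisfies (a), and on its regular part the potential of the conjugate heat kernel satisfies $\Ric+\nabla^2f=\frac1{2\tau}g$, where $\tau=-t$. For $x\in\XX_{<0}$, the tangent flow is Euclidean if and only if $x\in\RR$.
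\end{enumerate}
\end{Theorem}

These are Theorems~2.3, 2.5 and~2.6 of \cite{Bam20b}. They follow from an estimate for smooth flows. Let $\rrm(x,t)$ be the supremum of all $r$ such that $|{\Rm}|\le r^{-2}$ on $B(x,t,r)\times([t-r^2,t+r^2]\cap I)$.

\begin{Theorem}[Bamler]\label{Thm_cover}
Let $(M,(g_t)_{t\in I})$ be a closed Ricci flow and $z_0=(x_0,t_0)$, with $[t_0-2r^2,t_0]\subset I$ and $\NN_{z_0}(r^2)\ge-Y$. For $\eta>0$ and $\sigma\in(0,1)$, the set $\{\rrm<\sigma r\}\cap P^*(z_0;r)$ is covered by at most $C(n,Y,\eta)\,\sigma^{-(n-2)-\eta}$ balls $P^*(z;\sigma r)$ centered in this set.
\end{Theorem}

We do not revisit the stratification of $\SS$ by symmetries or the applications given in \cite{Bam20b}.

\section{Outline of the proof and structure of the paper}
We work with sequences of flows. In Part~\ref{Part_cone} we embed any finite family of selfsimilar points in $\IR^k\times\IR$, where $k$ is a number of directions in which the flow splits. The time coordinate is needed only if the flow is static. In Part~\ref{Part_reg} we show that a flow is regular if it splits $n-1$ directions, or if it is static and splits $n-3$ directions. Both statements reduce to the static case with $n-2$ directions, which is treated by slicing. So singular selfsimilar points fit into a space of parabolic dimension $n-2$. Part~\ref{Part_proofs} iterates this over scales and passes to the limit.

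\section{Conventions and preliminary results}

\subsection{Basic conventions and identities}
Flows are closed and connected unless they are limits. Dependence on $n$ is not indicated. A solution of $\square u=(\partial_t-\triangle)u=0$ is called \emph{caloric}. For $z=(x,t)$ and $s=t-\tau<t$ we write
\[ d\nu_{z;s}=K_z\,dg_s,\qquad K_z=(4\pi\tau)^{-n/2}e^{-f},\qquad \av F_{z,\tau}=\int_MF(\cdot,s)\,d\nu_{z;s}, \]
and we drop subscripts when they are clear. The Nash entropy is $\NN_z(\tau)=\av f-\frac n2$. Put
\[ S=\Ric+\nabla^2f-\tfrac1{2\tau}g,\qquad w=\tau(2\triangle f-|\nabla f|^2+R)+f-n. \]
We use the following standard identities:
\begin{gather}
\tfrac d{d\tau}\av F=-\av{\square F},\qquad \av{\DIV X}=\av{X\cdot\nabla f},\qquad \square R=2|{\Ric}|^2,\notag\\
\square|\nabla u|^2=-2|\nabla^2u|^2+2\nabla u\cdot\nabla\square u,\qquad \square\triangle u=2\Ric\cdot\nabla^2u+\triangle\square u,\notag\\
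\square(\tau f)=-w-\tfrac n2,\qquad \nabla w=2\tau\big(\DIV S-S(\nabla f)\big).\label{eq_w}
\end{gather}
In particular $\av R_\tau$ is non-increasing. Also $R\ge-n/(2T)$ once the flow has existed for a time $T$.

For a caloric map $y=(y_1,\dots,y_k)$ let $\Gamma=(\nabla y_a\cdot\nabla y_b)$ and $G_z(\tau)=\av\Gamma_{z,\tau}$. The matrix $G_z$ is non-decreasing, and $\tr G_z'=2\av{|\nabla^2y|^2}$. Moreover $\square|\nabla y|\le0$, and for $m\ge1$
\begin{equation}\label{eq_power}
-\square(1+|\nabla y|^2)^m\ge2m(1+|\nabla y|^2)^{m-1}|\nabla^2y|^2.
\end{equation}

\subsection{Known estimates}
Numbers refer to \cite{Bam20a}. In (K5)--(K7) we assume that the flow exists for a further backward time comparable to the square of the scale, and constants may depend on this ratio.

\begin{enumerate}[label=(K\arabic*),leftmargin=3em]
\item The distance $d_{W_1}(\nu_{z;s},\nu_{z';s})$ is non-decreasing in $s$. Each $\nu_{z;s}$ has a \emph{center} $p$, with $\nu_{z;s}(\{d_s(p,\cdot)\ge a\})\le Ce^{-a^2/10\tau}$ for all $a$ (2.7, 3.12, 3.14).

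\item We have $\av{|F-\av F|^2}\le2\tau\av{|\nabla F|^2}$ and $\av{|F-\av F|}\le C\sqrt\tau\av{|\nabla F|}$. If $y$ is caloric, $u\in\{|y|,|\nabla y|\}$ and $p\ge2$, then $\av{u^p}_\tau^{1/p}\le\av{u^2}_{p\tau}^{1/2}$ (\cite{HN14}; Sections~11 and~12).

\item Let $P$ be the heat flow from time $s$ to time $t$. Then $|\nabla PF|\le C(t-s)^{-1/2}\sup|F|$ (4.1). For $F\ge0$ and $p>1$, Wang's Harnack inequality \cite{Wan97,KS19} holds:
\[ (PF)^p(x')\le P(F^p)(x)\exp\frac{p\,d_t^2(x,x')}{4(p-1)(t-s)}. \]

\item We have $\NN_z(0)=0$, $(\tau\NN_z)'=\av w$, $(\tau\NN_z)''=-2\tau\av{|S|^2}$ and $\NN_z'=\av{|\nabla f|^2+R}-\frac n{2\tau}\le0$. If $s<t^*\le t_1,t_2$ and $R\ge R_{\min}$ from time $s$ on, then
\[ \NN_{z_1}(t_1-s)-\NN_{z_2}(t_2-s)\le\Big(\frac n{2(t^*-s)}-R_{\min}\Big)^{1/2}d_{W_1}(\nu_{z_1;t^*},\nu_{z_2;t^*})+\frac n2\log\frac{t_2-s}{t^*-s} \]
(5.2, 5.11).

\item If $p$ is a center of $\nu_{z;s}$, then $K_z(\cdot,s)\le Ce^{-\NN_z(\tau)}\tau^{-n/2}e^{-d_s^2(p,\cdot)/10\tau}$ (7.2). Also $w\le0$ and $K_z\ge(4\pi\tau)^{-n/2}e^{-\ell}$, where $\ell$ is the reduced distance from $z$ \cite[Section~9]{Per02}.

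\item Any subset of $P^*(z;Ar,-Ar^2,Ar^2)$ is covered by $C(A,\lambda)$ balls $P^*(\cdot\,;\lambda r)$ centered in the subset. The time-slices of this neighborhood have volume at most $C(A)r^n$ (9.8, 9.11).

\item There is a dimensional $\eps_0>0$ such that $\NN_z(r^2)\ge-\eps_0$ implies $\rrm(z)\ge\eps_0r$ (10.2). If $|{\Rm}|\le r^{-2}$ on $B(x,t,r)\times[t-r^2,t]$, then $|B(x,t,r)|\ge ce^{\NN_z(r^2)}r^n$ and $d_{W_1}(\nu_{z;t-r^2},\delta_x)\le Cr$ (6.1, 9.5).
\end{enumerate}

Following \cite{FL25a}, put
\[ d^*(z,z')=\inf\big\{r:\ |t-t'|\le r^2,\ d_{W_1}(\nu_{z;s},\nu_{z';s})\le r\text{ for }s=\max\{t,t'\}-r^2\big\}. \]
By (K1) this is a metric, at all scales for which the flow exists long enough. We denote its balls by $B^*(z,r)$. They satisfy $B^*(z,r)\subset P^*(z;r)\subset B^*(z,2r)$.

\subsection{Comparing conjugate heat kernel measures}

\begin{Lemma}\label{Lem_change}
Let $p>1$, and let $F\ge0$ be a function at time $s$. Then $\int F\,d\nu_{z';s}\le C(\int F^p\,d\nu_{z;s})^{1/p}$ in each of the following cases.
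\begin{enumerate}[label=(\alph*)]
\item $d^*(z,z')\le r$ and $t-s\ge C(p)r^2$. Here $C=C(p)$.
\item $z'=(x',t')$, $s<t'<t$ and $d_{W_1}(\delta_{x'},\nu_{z;t'})\le A\sqrt{t'-s}$. Here $C=C(p,A)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (a), take the $p$-th root of the Harnack inequality (K3) at time $t^*=\max\{t,t'\}-r^2$. Integrate it against $\nu_{z;t^*}\otimes\nu_{z';t^*}$ and apply H\"older's inequality. The exponential factor has bounded integral by (K1), because the two centers are at distance at most $Cr$. For (b), apply (K3) at time $t'$ and average in $x$ over $B(x',t',2A\sqrt{t'-s})$, which has $\nu_{z;t'}$-measure at least $\frac12$.
\end{proof}

\section{Integral almost properties}
An \emph{ancient sequence} is a sequence of Ricci flows with points $z_i$, whose backward existence times tend to infinity, such that $\liminf_i\NN_{z_i}(\tau)\ge-Y$ for all $\tau$. We suppress the index $i$ and refer to the sequence by its point $z$. Limits and the word ``bounded'' refer to $i\to\infty$, and $R\ge-o(1)$ on bounded time-intervals.

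We pass to subsequences freely, so that all monotone functions under discussion converge. A statement that holds for each fixed value of a parameter remains true if the parameter degenerates \emph{slowly} with $i$. Caloric functions are defined on backward time-intervals whose lengths tend to infinity, and forward for as long as the flow exists.

Put $W=\lim_{\tau\to\infty}\lim_i\NN_z(\tau)\in[-Y,0]$. By (K4), a sequence of points at bounded $d^*$-distance from $z$ is ancient with the same $W$. Blow-ups and slow blow-downs of ancient sequences are ancient.

We say that $F\to0$ \emph{in $L^p$} (at $z$) if $\int_a^b\av{|F|^p}_{z,\tau}\,d\tau\to0$ for all $0<a<b$. Boundedness in $L^p$ is defined in the same way.

\begin{Definition}
An ancient sequence $z$ is
\begin{enumerate}[label=(\roman*)]
\item \emph{selfsimilar} if $\NN_z(\tau)\to W$ for all $\tau>0$;
\item \emph{static} if $\av R_{z,\tau}\to0$ for all $\tau>0$;
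\item \emph{$k$-split}, by a caloric map $y$ to $\IR^k$, if $G_z(\tau)\to I$ for all $\tau>0$. This is vacuous for $k\le0$.
\end{enumerate}
A sequence $z'=(x',t')$ is \emph{visible} from $z$ if $t-t'>0$ and $d_{W_1}(\delta_{x'},\nu_{z;t'})$ are bounded.
\end{Definition}

A slow blow-down makes any ancient sequence selfsimilar with the same $W$, and it preserves (ii) and (iii). By (K5), $z'$ is visible if $t-t'\in[a,b]\subset(0,\infty)$ and $K_z(z')$ is bounded from below by a positive constant.

\begin{Lemma}\label{Lem_basic}
Let $z$ be an ancient sequence.
\begin{enumerate}[label=(\alph*)]
\item $\Ric$ and $\nabla^2f$ are bounded in $L^2$, $\nabla f$ is bounded in $L^4$, and $\av{f^2}_\tau\le C(Y)+o(1)$.
\item If $z$ is selfsimilar, then $\av w_\tau\to W$, and $S\to0$ in $L^2$. If $z$ is static, then $\Ric\to0$ in $L^2$.
\item If $z$ is split by $y$, then for all $p\ge0$ we have $|\nabla y|^p|\nabla^2y|^2\to0$ in $L^1$, and $\Gamma-I\to0$ in every $L^q$, $1\le q<\infty$.
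\item Let $z'$ be visible from $z$. A quantity tending to zero in $L^2$ at $z$ tends to zero in $L^1$ at $z'$. If $z$ is static, or split by $y$, then so is $z'$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We have $2\int_a^b\av{|{\Ric}|^2}d\tau=\av R_a-\av R_b$ and $\av R_\tau\le n/2\tau$. Concavity of $\tau\NN$ gives $\av w_b\ge2\NN(2b)$, so $S$ is bounded in $L^2$, and so is $\nabla^2f$. Next,
\[ \av{|\nabla f|^4}=\av{\DIV(|\nabla f|^2\nabla f)}\le C\av{|\nabla^2f|^2}^{1/2}\av{|\nabla f|^4}^{1/2}. \]
The bound on $\av{f^2}$ follows from (K2) and (K4). This proves (a), and the same formulas give (b).

In (c), $\nabla^2y\to0$ in $L^2$ by the formula for $\tr G'$. By (K2), $\av{|\nabla y|^p}_\tau$ is bounded for every $p$. So $|\nabla y|^{2p}|\nabla^2y|^2$ is bounded in $L^1$ by \eqref{eq_power}, and the Cauchy--Schwarz inequality gives the first assertion. The second follows from the $L^1$-Poincar\'e inequality and interpolation. Part (d) follows from Lemma~\ref{Lem_change}(b) and the monotonicity of $\av R$ and $G$.
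\end{proof}

\part{Cone splitting}\label{Part_cone}

\section{Estimates near almost selfsimilar points}
In this section $z$ is selfsimilar, and $u=\tau(f-W-\frac n2)$. By \eqref{eq_w}, $\square u=W-w$.

\begin{Proposition}\label{Prop_h}
There is a caloric function $h$ such that $e=u-h$ satisfies
\[ \av{e^2+|\nabla e|^2}_\tau\to0\quad\text{locally uniformly in }\tau>0,\qquad \nabla^2e\to0\quad\text{in }L^2. \]
Consequently $h(z)\to0$ and $\av{|\nabla h|^2}_\tau\le\frac n2\tau+o(1)$, and $\av{|h|^p+|\nabla h|^p}_\tau$ is bounded for all $p\ge1$.
\end{Proposition}

\begin{proof}
Let $h$ be caloric with $h=u$ at $\tau=T$. By \eqref{eq_w} and an integration by parts,
\[ \tfrac d{d\tau}\av{|\nabla e|^2}=2\av{|\nabla^2e|^2}+2\av{\nabla e\cdot\nabla w}=2\av{|\nabla^2e|^2}-4\tau\av{S\cdot\nabla^2e}\ge\av{|\nabla^2e|^2}-4\tau^2\av{|S|^2}. \]
Also $\frac d{d\tau}\av e=\av w-W$. Integrate both from $\tau$ to $T$, use Lemma~\ref{Lem_basic}(b) and the Poincar\'e inequality, and let $T\to\infty$ slowly. The consequences follow from $\av u=\tau(\NN-W)$, (K4) and (K2).
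\end{proof}

\begin{Lemma}\label{Lem_Liouville}
Let $y$ be a caloric function. If $\bar G(\tau)=\lim_iG_z(\tau)$ is bounded on $(0,\infty)$, then it is constant.
\end{Lemma}

\begin{proof}
We have $\av{(y-y(z))^2}_\tau=2\int_0^\tau G$. Put $Q=2\tau G-2\int_0^\tau G\ge0$, so that $Q'=2\tau G'$. For $\triangle_f=\triangle-\nabla f\cdot\nabla$, Bochner's formula gives $\av{(\triangle_fy)^2}=\frac12G'+\frac1{2\tau}G+\av{S(\nabla y,\nabla y)}$. Hence
\[ 0\le\big\langle(2\tau\triangle_fy+y-y(z))^2\big\rangle=\tau^2(Q/\tau)'+4\tau^2\av{S(\nabla y,\nabla y)}. \]
The last term tends to zero in $L^1_{\rm loc}(d\tau)$, since $\nabla y$ is bounded in $L^4$ by (K2). So $\bar G(\tau)-\tau^{-1}\int_0^\tau\bar G$ is non-negative and non-decreasing. It tends to zero as $\tau\to\infty$, because $\bar G$ is monotone and bounded. It therefore vanishes, and $\bar G$ is constant.
\end{proof}

\section{An almost splitting theorem}

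\begin{Proposition}\label{Prop_cone}
Let $z_0,\dots,z_m$ be selfsimilar sequences in the same flows, with $d^*(z_j,z_l)\le1$, and let $\theta_j=\lim(t_j-t_0)$. There are $k\ge0$ and $v_0,\dots,v_m\in\IR^k$ with $|v_j|\le C$ such that:
\begin{enumerate}[label=(\alph*)]
\item $z_0$ is $k$-split.
\item If $\theta_j\ne0$ for some $j$, then $\av R_{z_0,\tau}\to0$ for all $\tau\ge C$.
\item $\limsup d^*(z_j,z_l)\le C(|v_j-v_l|+|\theta_j-\theta_l|^{1/2})$.
\end{enumerate}
The constant $C$ is dimensional.
\end{Proposition}

\begin{proof}
Index the objects of Proposition~\ref{Prop_h} by $j$, and put $y_j=h_j-h_0$.

\begin{Claim}
At $z_0$, the function $\bar G$ of $y_j$ is a constant, at most $C$, and (b) holds.
\end{Claim}

\begin{proof}
Take $j=1$ and $\theta=t_1-t_0=\tau_1-\tau_0$. Put $\sigma_j=\tau_j\tr S_j=\triangle u_j+\tau_jR-\frac n2$. The definition of $w$ and the equation $\square e_1=W_1-w_1$ give
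\[ |\nabla u_1|^2=u_1+\tfrac n2\tau_1-\tau_1^2R+2\tau_1\sigma_1+\tau_1\square e_1. \]
Average at $z_0$ and use $\av{\nabla u_0\cdot\nabla u_j}=\tau_0\av{\triangle u_j}$. We obtain
\[ \av{|\nabla u_1-\nabla u_0|^2}+\theta^2\av R=\av{h_1}+\tfrac n2\theta+\av{e_1+2\theta\sigma_1+\tau_0\sigma_0}-\tau_1\tfrac d{d\tau}\av{e_1}. \]
Here $\av{h_1}$ does not depend on $\tau$. At $z_1$, the quantities $e_1$ and $\sigma_1$ tend to zero in $L^2$. Also $\nabla e_1\to0$ in $L^3$, because it tends to zero in $L^2$ and is bounded in $L^4$. By Lemma~\ref{Lem_change}(a), on $\{\tau>C\}$ the last two terms above tend to zero as distributions in $\tau$, and we may replace $u_1-u_0$ by $y_1$. So
\[ \bar G(\tau)+\theta_1^2\lim\av R_\tau\quad\text{is constant for almost all }\tau>C. \]
At $\tau=2C$ both terms are bounded by a dimensional constant, by Proposition~\ref{Prop_h}, (K2) and Lemma~\ref{Lem_change}(a). As $\lim\av R\ge0$, the function $\bar G$ is bounded, and it is constant by Lemma~\ref{Lem_Liouville}. If $\theta_1\ne0$, then $\lim\av R_\tau$ is constant for $\tau>C$. It is at most $n/2\tau$, so it vanishes.
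\end{proof}

Lemma~\ref{Lem_Liouville} now applies to every linear combination of the $y_j$ with fixed coefficients. So $\bar G$ is a semidefinite quadratic form on the space of coefficients. Identify the quotient by its kernel isometrically with $\IR^k$, and let $v_j$ be the class of $y_j$. An orthonormal basis gives (a).

For (c), put $y=h_l-h_j$, $a=|v_l-v_j|$ and $\theta=\theta_l-\theta_j$. Lemma~\ref{Lem_change}(a) and (K2) give $\av{|\nabla y|^2}_{z_j,\tau}\le Ca^2+o(1)$ for large $\tau$. By monotonicity this holds for all $\tau$. Consider the overlap
\[ \Theta(s)=\int_M\frac{K_jK_l}{K_j+K_l}\,dg_s=\frac12-\frac14\int_M\frac{(K_j-K_l)^2}{K_j+K_l}\,dg_s. \]
The first integrand is homogeneous of degree one in two solutions of the conjugate heat equation. Hence
\[ -\Theta'=2\int_M\frac{K_j^2K_l^2}{(K_j+K_l)^3}|\nabla f_l-\nabla f_j|^2\,dg\le\int_M\min\{K_j,K_l\}\,|\nabla f_l-\nabla f_j|^2\,dg. \]
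Now $\tau_l(\nabla f_l-\nabla f_j)=\nabla y+\nabla e_l-\nabla e_j-(t_l-t_j)\nabla f_j$. Estimate $\nabla e_l$ against $K_l$ and the other terms against $K_j$. For $\tau=t_j-s>2|\theta|$ this gives
\[ -\Theta'\le C(a^2\tau^{-2}+\theta^2\tau^{-3})+o(1), \]
locally uniformly in $\tau$. By the gradient estimate (K3) and duality, $\int|K_j-K_l|\,dg\le C\tau^{-1/2}$ for large $\tau$. So $\Theta\ge\frac12-C\tau^{-1/2}$ there. Integrating, we find $\Theta(t_j-r^2)\ge\frac14$ for large $i$ whenever $r>C(a+|\theta|^{1/2})$. Then $\int\min\{K_j,K_l\}\,dg\ge\frac14$ at that time. By (K1) the two centers are at distance at most $Cr$, so $d^*(z_j,z_l)\le Cr$.
\end{proof}

\part{Local regularity theory}\label{Part_reg}

\section{Smooth limits and invariance of the entropy}

\subsection{Smooth limits}

\begin{Lemma}\label{Lem_flat}
\begin{enumerate}[label=(\alph*)]
\item If an ancient sequence converges smoothly to a constant flow on $U\times(-\infty,0]$, with $U$ complete and flat, then $U=\IR^n$ and $W=0$. In particular, $W=0$ if and only if $\rrm(z)\to\infty$.
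\item If $[t-2r^2,t]\subset I$, $\NN_z(r^2)\ge-Y$ and $\rrm(z)\ge r$, then $\NN_z(cr^2)\ge-\eps$ for some $c(Y,\eps)>0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By (K7), $U$ has Euclidean volume growth, so $U=\IR^n$. By (K5), the kernels $K_z$ subconverge smoothly, and the limit is at least the Gaussian. Its mass is at most one, so it is the Gaussian and no mass is lost. Since $\av{f^2}$ is bounded, $\NN_z(\tau)\to0$. The equivalence follows from (K7) and Hamilton's compactness theorem \cite{Ham95}. Part (b) follows from (a) by blowing up a sequence of counterexamples.
\end{proof}

Suppose that $z$ is an ancient sequence, at time $0$, with $\rrm(z)$ bounded from below. Starting at $z$, form chains of backward parabolic neighborhoods, each centered at a point $\zeta$ of the previous one and of radius $c\min\{1,\rrm(\zeta)\}$. Apply the local form of Hamilton's compactness theorem to the union of all chains of bounded length with radii bounded from below, and diagonalize. The injectivity radius is controlled by (K7). We obtain a smooth limit spacetime $\UU$, which we call the \emph{regular past} of $z$. Let $U$ be its final time-slice. It has the following properties.

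\begin{enumerate}[label=(U\arabic*),leftmargin=3em]
\item Every point of $\UU$ is reached from $z$ by a curve along which time does not increase. The function $\rrm$ converges locally uniformly on $\UU$. If such a curve has finite length and $\lim\rrm$ has a positive lower bound along it, then it has an endpoint in $\UU$.
\item The function $\NN_\zeta(\tau)$ converges locally uniformly on $\UU\times(0,\infty)$. A caloric function $y$ with $G_z(\tau)$ bounded for each $\tau$ converges smoothly after subtracting $y(z)$.
\item $K_z$ converges smoothly at negative times to a positive function. So a smoothly convergent quantity that tends to zero in $L^1$ vanishes on all of $\UU$.
\end{enumerate}

Property (U1) holds by construction. By (K7), on the neighborhoods above $d^*$ is bounded by a multiple of the usual parabolic distance. So (U2) follows from (K4), Lemma~\ref{Lem_change}(a) and parabolic regularity. Property (U3) follows from the two bounds in (K5).

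\subsection{Variation of the entropy}
Let $\psi$ be caloric and let $\alpha$ be an affine function of time. Put
\[ V=\alpha\,\partial_t+\nabla\psi,\qquad E=\alpha\Ric-\nabla^2\psi+\tfrac12\alpha'g. \]

\begin{Proposition}\label{Prop_invariance}
Suppose that $E\to0$ in $L^2$ at $z$. Consider a region before the time of $z$ on which the flows and $V$ converge smoothly, $K_z$ converges to a positive function, and $\NN_\zeta(\tau)$ converges locally uniformly. On this region, $\lim\NN_\zeta(\tau)$ is constant along the trajectories of $V+\alpha'\tau\partial_\tau$.
\end{Proposition}

\begin{proof}
We first compute on a single flow. The flow $\Phi_a$ of $V$ maps time-slices to time-slices and multiplies time differences by $e^{\alpha'a}$. Fix a point $\zeta$ and a function $\varphi$ at a time $s$ which is $\tau$ earlier than $\zeta$. Let $\phi$ be the caloric extension of $\varphi$, and let $s_a$ be the image of $s$ under $\Phi_a$. Since $\square(V\phi)=2E\cdot\nabla^2\phi$,
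\begin{equation}\label{eq_var}
\frac d{da}\Big|_{a=0}\int\varphi\circ\Phi_{-a}\,d\nu_{\Phi_a\zeta;s_a}=V\phi(\zeta)-\av{V\phi}_{\zeta,\tau}=2\int_0^\tau\av{E\cdot\nabla^2\phi}_{\zeta,\tau'}\,d\tau'.
\end{equation}
For the first equality, note that the $a$-derivative of the caloric extension of $\varphi\circ\Phi_{-a}$ is caloric and equals $-V\phi$ at time $s$. By Bochner's formula, $2\int_0^\tau\av{|\nabla^2\phi|^2}\le\av{|\nabla\varphi|^2}_\tau$. So
\begin{equation}\label{eq_var2}
\big|V\phi(\zeta)-\av{V\phi}_{\zeta,\tau}\big|^2\le2\av{|\nabla\varphi|^2}_{\zeta,\tau}\int_0^\tau\av{|E|^2}_{\zeta,\tau'}\,d\tau'.
\end{equation}

Take $\varphi$ to be the potential of $K_\zeta$ at time $s$, and put $\tau_a=e^{\alpha'a}\tau$. Since relative entropy is non-negative,
\[ \NN_{\Phi_a\zeta}(\tau_a)+\frac n2\le\int\varphi\circ\Phi_{-a}\,d\nu_{\Phi_a\zeta;s_a}+\log\int(4\pi\tau_a)^{-n/2}e^{-\varphi}\,\Phi_a^*dg_{s_a}. \]
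Equality holds at $a=0$, so the two sides have the same derivative there. The logarithm has derivative $\av{-\frac n2\alpha'-\alpha R+\triangle\psi}=-\av{\tr E}$. By \eqref{eq_var2} and (K4), for $\tau$ in a compact interval,
\[ \big|(V+\alpha'\tau\partial_\tau)\NN_\zeta(\tau)\big|\le C\Big(\int_0^\tau\av{|E|^2}_{\zeta,\tau'}\,d\tau'\Big)^{1/2}+C\av{|E|}_{\zeta,\tau}. \]
Integrate in $\zeta$ against $\nu_{z;t}\,dt$ over a compact time-interval. By the reproduction formula the right-hand side tends to zero. So the continuous function $\lim\NN$ is annihilated by $V+\alpha'\tau\partial_\tau$ in the sense of distributions.
\end{proof}

\begin{Proposition}\label{Prop_rigid}
Let $z$ be static and $(n-2)$-split by $y$, with $\rrm(z)$ bounded from below. If the component through $z$ of $\{y=y(z)\}\subset U$ is complete, then $W=0$.
\end{Proposition}

\begin{proof}
By (U3), $\UU$ is Ricci flat and the fields $\nabla y_a$ are parallel and orthonormal. So $\UU$ is flat. Proposition~\ref{Prop_invariance} applies to $V=\nabla y_a$ and to $V=\partial_t$. Hence $\lim\NN_\zeta(\tau)$ is constant along these fields, on the final slice as well by continuity. By Lemma~\ref{Lem_flat}(b), at each point of $\UU$ this limit exceeds $-\eps_0$ for some $\tau$. So by (K7), $\lim\rrm$ is bounded from below along each trajectory. By (U1), the trajectories of $\pm\nabla y_a$ and $-\partial_t$ are complete.

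Therefore $U$ is covered by the product of the complete level set with $\IR^{n-2}$. So $U$ is complete, $\UU=U\times(-\infty,0]$, and Lemma~\ref{Lem_flat}(a) applies.
\end{proof}

\section{The Slicing Theorem}

\subsection{Statement of the result}
Throughout this section $k=n-2$.

\begin{Proposition}[Slicing Theorem]\label{Prop_slice}
Let $z_0=(x_0,0)$ be static and $k$-split by $y$, and put $K_0=K_{z_0}$. There are level sets $\Sigma=\{y(\cdot,t)=a\}\times\{t\}$, with $t\in[-2,-1]$ and $a$ depending on $i$, such that:
\begin{enumerate}[label=(\alph*)]
\item $\max_\Sigma K_0$ is bounded from below by a positive constant.
\item $\int_\Sigma|\nabla K_0|^3\,d\mathcal H^2$ is bounded.
\item If $z\in\Sigma$, $K_0(z)$ is bounded from below by a positive constant and $r\to0$, then the flow rescaled by $r^{-1}$ is static at $z$ and $k$-split there by a linear transform of $y$.
\end{enumerate}
\end{Proposition}

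For a caloric map $y$ to $\IR^k$ put
\[ \omega=dy_1\wedge\dots\wedge dy_k,\qquad J=|\omega|=\sqrt{\det\Gamma},\qquad D_z(\tau)=\sqrt{\det G_z(\tau)}. \]
For $k=0$ these equal $1$. Under $y\mapsto By$, both $J$ and $D_z$ are multiplied by $|\det B|$. The next lemma replaces the Transformation Theorem.

\begin{Lemma}\label{Lem_det}
There is a dimensional $C_0\ge1$ such that, whenever $D_z(\tau)>0$,
\[ D_z(\tau)\big(1-C_0\tau(\log D_z)'(\tau)\big)\le\av J_{z,\tau}\le D_z(n\tau). \]
\end{Lemma}

\begin{proof}
For the upper bound, normalize $y$ so that $G_z(n\tau)=I$. By Hadamard's and H\"older's inequalities and hypercontractivity (K2),
\[ \av J_\tau\le\prod_a\av{|\nabla y_a|^n}_\tau^{1/n}\le\prod_a\av{|\nabla y_a|^2}_{n\tau}^{1/2}=1. \]

For the lower bound, normalize so that $G_z(\tau)=I$. Then $(\log D_z)'=\av{|\nabla^2y|^2}$. Let $v$ range over the unit vectors $e_a$ and $(e_a+e_b)/\sqrt2$, $a<b$, and put $y_v=v\cdot y$. Pointwise,
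\[ J\ge1+\tfrac12\tr(\Gamma-I)-C\sum_v(|\nabla y_v|-1)^2. \]
Near $\Gamma=I$ this is Taylor's formula, since the numbers $|\nabla y_v|^2$ are linear coordinates for $\Gamma$. Away from $I$ the sum is at least $c(1+|\Gamma|)$, so the right-hand side is negative if $C$ is large. The linear term has average zero. Since $\av{|\nabla y_v|^2}=1$, the Poincar\'e inequality gives
\[ \av{(|\nabla y_v|-1)^2}=2\big(1-\av{|\nabla y_v|}\big)\le2\big(1-\av{|\nabla y_v|}^2\big)\le4\tau\av{|\nabla^2y_v|^2}.\qedhere \]
\end{proof}

\subsection{Proof of the Slicing Theorem}
With the metric connection in the time direction, $\square\,dy_a=0$. Hence $\square\omega=0$ if $k\le1$, and $|\square\omega|\le C|\nabla y|^{k-2}|\nabla^2y|^2$ otherwise. By Kato's inequality, the distribution
\[ \mu_y=|\square\omega|-\square J \]
is a non-negative measure on spacetime. It is also multiplied by $|\det B|$ under $y\mapsto By$. Put $\mu=\mu_y+|R|\,dg\,dt$. We claim that
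\begin{equation}\label{eq_total}
\int_{M\times[-3,-1]}K_0\,d\mu\to0.
\end{equation}
The terms $|R|$ and $|\square\omega|$ are covered by Lemma~\ref{Lem_basic}. The integral of $-K_0\square J$ over $\tau\in[a,b]$ is $\av J_b-\av J_a$. Since $J\to1$ in $L^1$, this tends to zero for suitable $a\in[\frac12,1]$ and $b\in[3,4]$.

Fix $\Lambda=e^{4C_0}$ and $\kappa,\delta\in(0,1)$. Let $Z_\kappa$ be the set of $z\in M\times[-2,-1]$ with $K_0(z)\ge\kappa$. Call $z\in Z_\kappa$ \emph{good} if
\begin{equation}\label{eq_good}
D_z(\Lambda\tau)<(1+\delta)D_z(\tau)\quad\text{and}\quad\tau\av R_{z,\tau}<\delta\qquad\text{for all }\tau\in(0,1].
\end{equation}
If $z$ is not good, let $r^2=r_z^2$ be the largest $\tau$ at which \eqref{eq_good} fails, and put $D=D_z(r^2)$. Every sequence in $Z_\kappa$ is visible from $z_0$, hence static and split by $y$. So $\sup_zr_z\to0$, and $0<D\le D_z(1)\le2$ for large $i$. Let $\Pi=(y,t)$, a map from spacetime to $\IR^k\times\IR$.

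\begin{Claim}\label{Cl_charge}
There are constants $A,C$, depending on $Y,\kappa,\delta$, such that for large $i$ every $z\in Z_\kappa$ that is not good satisfies
\[ |\Pi(B^*(z,5Ar))|\le Cr^nD,\qquad r^nD\le C\int_{B^*(z,Ar)\cap\{t\le-1\}}K_0\,d\mu. \]
\end{Claim}

\begin{proof}
Put $\td y=G_z(r^2)^{-1/2}y$, and mark the associated objects with a tilde. For $\tau\ge r^2$ we have $\td G_z(\tau)\ge I$, and $\det\td G_z$ grows by at most $(1+\delta)^2$ when $\tau\le1$ is multiplied by $\Lambda$. So $\td G_z(A'r^2)\le C(A')I$ for each fixed $A'$. By (K2), all moments of $|\nabla\td y|$ are bounded at these scales.

Lemma~\ref{Lem_change}(a) and the Poincar\'e inequality now give $|\td y-\td y(z)|\le C(A)r$ on $B^*(z,5Ar)$. This ball has time extent at most $50A^2r^2$. So its image under $\Pi$ lies in the product of an ellipsoid and an interval, of volume at most $C(A)r^{k+2}D$. This is the first inequality, for any $A$.

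For the second, let $f_0$ be the potential of $K_0$. By \eqref{eq_w} and $w\le0$ we have $\square(|t|f_0)\ge-\frac n2$. So $\av{|t|f_0}_{z,\tau}\le C$ for $\tau\le1$. Since $f_0\ge-C$ by (K5), Markov's inequality gives, for small $\kappa'$,
\begin{equation}\label{eq_Markov}
\nu_{z;t-\tau}(\{K_0<2\kappa'\})\le C/|{\log\kappa'}|\qquad(\tau\le1).
\end{equation}
Also $K_z\le C\tau^{-n/2}$. We distinguish which inequality in \eqref{eq_good} fails at $r^2$.

\emph{Case 1: $r^2\av R_{z,r^2}\ge\delta$.} By monotonicity, $\int_{r^2/2}^{r^2}\av R\,d\tau\ge\delta/2$. As in Lemma~\ref{Lem_basic}, $\int_{r^2/2}^{r^2}\av{R^2}\,d\tau\le Cr^{-2}$. By (K1) and \eqref{eq_Markov}, the complement of $B^*(z,Ar)\cap\{K_0\ge2\kappa'\}$ has arbitrarily small $\nu_z$-measure on these slices if $A$ is large and $\kappa'$ is small. By the Cauchy--Schwarz inequality we may choose them so that the integral of $|R|K_z$ over this set is at least $\delta/4$. On this set $K_z\le Cr^{-n}K_0$. Since $D\le2$, the second inequality follows.

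\emph{Case 2: $D_z(\Lambda r^2)=(1+\delta)D$.} Put $\tau_1=r^2/n$. Since \eqref{eq_good} holds at $\Lambda r^2$, there is a $\tau_2\in[\Lambda r^2,\Lambda^2r^2]$ at which $\tau(\log D_z)'\le\delta/\log\Lambda$. Lemma~\ref{Lem_det} gives
\[ \av{\td J}_{z,\tau_2}\ge(1+\delta)\big(1-\tfrac14\delta\big)\ge1+\tfrac12\delta,\qquad\av{\td J}_{z,\tau_1}\le1. \]
We have to move this gain from $K_z$ to $K_0$ and localize it. All spacetime integrals below are over $M\times[t-\tau_2,t-\tau_1]$.

Let $\chi:\IR\to[0,1]$ be smooth, equal to $0$ below $\kappa'$ and to $1$ above $2\kappa'$. Let $v$ solve the conjugate heat equation with $v=\chi(K_0)K_z$ at time $t-\tau_1$. By the maximum principle,
\[ 0\le v\le K_z,\qquad v\le C(\kappa')r^{-n}K_0. \]
The mass of $K_z-v$ is bounded by \eqref{eq_Markov}, and $\av{\td J^2}_{\tau_2}\le C$. So for small $\kappa'$,
\begin{equation}\label{eq_gain}
\int v\,d\mu_{\td y}\ge-\int v\,\square\td J=\int_Mv\td J\,dg_{t-\tau_2}-\int_Mv\td J\,dg_{t-\tau_1}\ge\tfrac13\delta.
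\end{equation}

Let $\psi$ be caloric with initial value $r^{-1}d_{t-\tau_2}(p,\cdot)$, where $p$ is a center of $\nu_{z;t-\tau_2}$. Then
\[ \psi\ge0,\qquad|\nabla\psi|\le r^{-1},\qquad\av{\psi^2}_{z,\tau_2}\le C,\qquad d^*(z,\cdot)\le r(\psi+C). \]
By \eqref{eq_power}, the function $F=\td J+C(1+|\nabla\td y|^2)^n$ satisfies $\mu_{\td y}\le-\square F$. Since $\psi\,\square F=\square(\psi F)+2\nabla\psi\cdot\nabla F$,
\[ \int\psi K_z\,d\mu_{\td y}\le\av{\psi F}_{\tau_2}+\frac2r\int_{\tau_1}^{\tau_2}\av{|\nabla F|}\,d\tau\le C. \]
In the last step we used $|\nabla F|\le C(1+|\nabla\td y|)^{2n}|\nabla^2\td y|$ and $2\int_0^{\tau_2}\av{|\nabla^2\td y|^2}\le\tr\td G_z(\tau_2)\le C$. So for large $A$ the complement of $B^*(z,Ar)$ contributes at most $\delta/6$ to the first integral in \eqref{eq_gain}. The second inequality follows from $v\le Cr^{-n}K_0$ and $\mu_y=D\mu_{\td y}$.
\end{proof}

By Vitali's covering lemma, the points of $Z_\kappa$ that are not good are covered by balls $B^*(z,5Ar_z)$ such that the balls $B^*(z,Ar_z)$ are disjoint. By Claim~\ref{Cl_charge} and \eqref{eq_total}, the image of these points under $\Pi$ lies in a set $\Omega\subset\IR^k\times\IR$ with $|\Omega|\to0$. This remains true if we let $\kappa,\delta\to0$ slowly, which we now do.

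By Lemma~\ref{Lem_basic} and Fubini's theorem, we can choose $t\in[-2,-1]$ such that the slice $\Omega_t$ satisfies $|\Omega_t|\to0$ and, with averages taken at $z_0$ on this slice,
\[ \av{|J^2-1|}\to0,\qquad\av{|\nabla f_0|^3J}\le C,\qquad\av{(1+|\nabla y|)^{2k}(|\nabla^2y|+|\nabla f_0|)}\le C. \]
By the coarea formula and $K_0\le C$,
\[ \int_{\IR^k}\int_{\{y=a\}}|\nabla K_0|^3\,d\mathcal H^2\,da=\av{K_0^2|\nabla f_0|^3J}\le C. \]
Let $\Omega'\subset\IR^k$ be the union of $\Omega_t$ and the set of $a$ for which the inner integral exceeds a constant $L$. Then $|\Omega'|\le C/L+o(1)$.

If $k=0$, then $\Omega'$ is empty for large $L$. Otherwise, let $\Gamma^\sharp$ be the adjugate of $\Gamma$. For a compactly supported vector field $X$ on $\IR^k$,
\[ J^2(\DIV X)\circ y=\sum_{a,b}\Gamma^\sharp_{ab}\,\nabla(X_a\circ y)\cdot\nabla y_b. \]
Integrating by parts gives $|\av{J^2(\DIV X)\circ y}|\le C\sup|X|$. So the measure $y_*(J^2\nu_{z_0;t})$ has a density whose total variation is at most $C$. The Sobolev inequality yields
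\[ \nu_{z_0;t}(y^{-1}(\Omega'))\le C|\Omega'|^{1/k}+o(1)\le\tfrac14 \]
for large $L$ and $i$. Since $\av{f_0^2}\le C$, the set $\{K_0\ge c\}$ has measure at least $\frac12$ for some $c>0$. So it contains a point whose image $a$ is not in $\Omega'$.

The level set through this point satisfies (a) and (b), and all of its points in $Z_\kappa$ are good. At a point as in (c), the inequalities \eqref{eq_good} hold with $\delta\to0$. Since $G_z$ is monotone, $G_z(r^2)^{-1/2}G_z(\tau r^2)G_z(r^2)^{-1/2}\to I$ for every $\tau>0$. Also $r^2\av R_{z,\tau r^2}\to0$. This proves (c). \qed

\section{The \texorpdfstring{$\eps$}{epsilon}-regularity theorem}

\subsection{Statement of the main result}

\begin{Proposition}\label{Prop_eps}
If an ancient sequence is $(n-1)$-split, or if it is static and $(n-3)$-split, then $W=0$.
\end{Proposition}

We will deduce this from a weaker statement.

\begin{Proposition}\label{Prop_eps2}
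If an ancient sequence is static and $(n-2)$-split, then $W=0$.
\end{Proposition}

In both proofs we may assume, after a slow blow-down, that the sequence $z_0=(x_0,0)$ is selfsimilar. Let $h$ be as in Proposition~\ref{Prop_h}. Suppose that $z$ is visible from $z_0$, at a time in $[-2,-1]$, and that $\rrm(z)$ is bounded from below. On the regular past of $z$, including its final slice, the functions $K_0$ and $h$ converge smoothly. By Lemma~\ref{Lem_basic}(d) and (U3), their limits satisfy
\begin{equation}\label{eq_K0}
K_0=(4\pi|t|)^{-n/2}\exp\big({-W}-\tfrac n2-h/|t|\big).
\end{equation}

\subsection{Proof of Proposition~\ref{Prop_eps2}}
Let $\Sigma$ be given by the Slicing Theorem.

\begin{Claim}\label{Cl_pick}
For each $\kappa>0$, the function $(K_0-\kappa)_+^4/\rrm$ is bounded on $\Sigma$.
\end{Claim}

\begin{proof}
Suppose not. Let $z\in\Sigma$ be a maximum point, and put $r=\rrm(z)$ and $b=K_0(z)-\kappa$. Then $b\le C$ and $r/b^4\to0$. Rescale by $r^{-1}$. By Proposition~\ref{Prop_slice}(c), $z$ becomes static and split by a linear transform of $y$. Let $\Sigma_\infty\subset U$ be the component through $z$ of the limit level set. By (U3) and the implicit function theorem, its compact pieces are smooth limits of pieces of $\Sigma$.

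After rescaling, $\int_\Sigma|\nabla K_0|^3\le Cr$. By Morrey's inequality, the oscillation of $K_0$ on each such connected piece is $O(r^{1/3})=o(b)$. By the choice of $z$, it follows that $\lim\rrm\ge1$ on $\Sigma_\infty$. So $\Sigma_\infty$ is complete by (U1). Proposition~\ref{Prop_rigid} and Lemma~\ref{Lem_flat} give $\rrm(z)\to\infty$ in the rescaled flows, whereas $\rrm(z)=1$.
\end{proof}

Let $z\in\Sigma$ be a maximum point of $K_0$. It is visible, hence static and split by $y$. By Claim~\ref{Cl_pick}, $\rrm(z)$ is bounded from below. Consider a curve of finite length starting at $z$ in the limit level set in $U$. Along it $h$ is bounded, by Lemma~\ref{Lem_change}(a). So $K_0$ is bounded from below by \eqref{eq_K0}, and so is $\lim\rrm$ by Claim~\ref{Cl_pick}. By (U1), the component of this level set through $z$ is complete. Proposition~\ref{Prop_rigid} gives $W=0$ for $z$, and hence for $z_0$. \qed

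\subsection{Proof of Proposition~\ref{Prop_eps}}
We may assume that the manifolds are oriented. Indeed, on the orientation cover the conjugate heat kernel at a lift of $z_0$ pushes forward to $\nu_{z_0}$. So lifting does not decrease the entropy, and it preserves the static and splitting properties. The conclusion is equivalent to $\rrm(z_0)\to\infty$, which descends.

\emph{Suppose first that $z_0$ is $(n-1)$-split.} Let $X_a=\nabla y_a$ for $a<n$, and let $X_n$ be dual to $*(dy_1\wedge\dots\wedge dy_{n-1})$. For each of these fields,
\[ \av{\Ric(X,X)}=\big\langle(\DIV X)^2-\tr(\nabla X\circ\nabla X)+(\nabla_XX-(\DIV X)X)\cdot\nabla f\big\rangle. \]
By Lemma~\ref{Lem_basic}, the right-hand side tends to zero in $L^1_{\rm loc}(d\tau)$. The same lemma shows that $\sum_aX_a\otimes X_a-g\to0$ in $L^2$ and that $\Ric$ is bounded in $L^2$. So $\av R\to0$ in $L^1_{\rm loc}(d\tau)$. By monotonicity $z_0$ is static, and Proposition~\ref{Prop_eps2} applies.

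\emph{Suppose now that $z_0$ is static and $(n-3)$-split.} For $n=2$ this is Proposition~\ref{Prop_eps2}, so let $n\ge3$. Normalize $y(z_0)=0$. We have $\nabla^2h-\frac12g=\tau S-\tau\Ric-\nabla^2e\to0$ in $L^2$. We claim that, in every $L^p$,
\begin{equation}\label{eq_cone}
\nabla h\cdot\nabla y_a-\tfrac12y_a\to0,\qquad|\nabla h|^2-h-\tfrac n2\tau\to0.
\end{equation}
The gradients of both expressions tend to zero in $L^1$. So do their averages, because $\av{\nabla h\cdot\nabla\phi}=\tau\av{\triangle\phi}-\av{\nabla e\cdot\nabla\phi}$ for every $\phi$. Both expressions are bounded in every $L^p$. So \eqref{eq_cone} follows from the $L^1$-Poincar\'e inequality and interpolation.

On the time-slice $-1$ put $q=h+\frac n2-\frac14|y|^2$.

\begin{Claim}\label{Cl_q}
If $z=(x,-1)$ is visible and $\lim q(z)>0$, then $\rrm(z)$ is bounded from below.
\end{Claim}

\begin{proof}
By \eqref{eq_cone} and Lemma~\ref{Lem_basic}(d), the matrix $G_z$ of the caloric map $(y,h)$ satisfies
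\[ \lim_{\tau\to0}\lim_iG_z(\tau)=\lim_i\begin{pmatrix}I&\frac12y(z)\\[2pt]\frac12y(z)^T&h(z)+\frac n2\end{pmatrix}. \]
The determinant is $\lim q(z)>0$. So every sufficiently slow blow-up at $z$, by factors $r^{-1}\to\infty$, is static and $(n-2)$-split. By Proposition~\ref{Prop_eps2}, $\rrm(z)/r\to\infty$. This is impossible if $\rrm(z)\to0$, since then we may choose $r\ge\rrm(z)$.
\end{proof}

By the Poincar\'e inequality, $\av q_{z_0,1}\ge\frac n2-\frac{n-3}2-o(1)$, and $\av{q^2}$ is bounded. So there is a visible $z$ with $q(z)\ge1$. Let $U$ be the final slice of its regular past. On $U$ we have $\Ric=0$, the fields $\nabla y_a$ are parallel and orthonormal, $\nabla^2h=\frac12g$, and the expressions in \eqref{eq_cone} vanish. So on $\{q>0\}$ the function $\rho=2\sqrt q$ satisfies
\[ |\nabla\rho|=1,\qquad\nabla\rho\cdot\nabla y_a=0,\qquad\nabla^2\big(\tfrac12\rho^2\big)=g-\sum_ady_a^2. \]
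By Claim~\ref{Cl_q} and (U1), a curve of finite length in $U$ along which $\rho$ stays away from zero has an endpoint. So the component $L$ through $z$ of the level set of $(y,\rho)$ is a complete surface. For the same reason, the flows of $\nabla y_a$ and $\nabla\rho$ define an isometric embedding
\[ \IR^{n-3}\times\big((0,\infty)\times L,\ d\rho^2+\rho^2g_L\big)\longrightarrow U. \]
Since $\Ric=0$, the metric $g_L$ has curvature $1$. Since $L$ is orientable, it is the unit sphere. By \eqref{eq_K0},
\[ 1\ge\int_UK_0\,dg\ge e^{-W}\int_{\IR^{n-3}\times\IR^3}(4\pi)^{-n/2}e^{-(|y|^2+\rho^2)/4}=e^{-W}. \]
Hence $W=0$. \qed

\part{Proofs of the main theorems}\label{Part_proofs}

\section{Proof of Theorem~\ref{Thm_cover}}

\begin{Lemma}\label{Lem_step}
There is a dimensional $C_1$ such that for all $Y<\infty$ and $\lambda\in(0,1)$ the following holds for some $\delta>0$. Suppose that $m$ points have pairwise $d^*$-distances in $[\frac12\lambda r,r]$, and that each of them satisfies
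\[ \NN_z(\delta^{-1}r^2)\ge-Y,\qquad\NN_z(\delta r^2)\le\min\{-\eps_0,\ \NN_z(\delta^{-1}r^2)+\delta\}. \]
Then $m\le C_1\lambda^{-(n-2)}$.
\end{Lemma}

\begin{proof}
Otherwise, rescale to $r=1$, fix $m=\lfloor C_1\lambda^{2-n}\rfloor+1$ and let $\delta\to0$. We obtain $m$ selfsimilar sequences with $W\le-\eps_0$. By Proposition~\ref{Prop_cone}, the points $(v_j,\theta_j)$ lie in a ball of radius $C$ in $\IR^k\times\IR$ and are $c\lambda$-separated in the parabolic metric.

If all $\theta_j$ vanish, then $m\le C\lambda^{-k}$, and $k\le n-2$ by Proposition~\ref{Prop_eps}. If some $\theta_j\ne0$, then $m\le C\lambda^{-k-2}$. In this case a slow blow-down at $z_0$ is static and $k$-split, so $k\le n-4$ by Proposition~\ref{Prop_eps}. Either way $m\le C\lambda^{2-n}$, which is a contradiction if $C_1>C$.
\end{proof}

By (K4) and (K6), $P^*(z_0;r)$ is a union of boundedly many sets of $d^*$-diameter at most $r/10$, on which $\NN(r^2/100)\ge-Y'(Y)$. After rescaling, it suffices to consider a set $Z$ of diameter at most $1$ on which $\NN(1)\ge-Y'$ and $\rrm<\sigma$, with $\sigma$ small. By (K7), $\NN(\tau)<-\eps_0$ on $Z$ for $\sigma^2/\eps_0^2\le\tau\le1$.

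Fix $\lambda$ with $C_1\le\lambda^{-\eta/2}$, and let $\delta$ be given by Lemma~\ref{Lem_step} for $Y'$ and $\lambda$. Choose $N$ with $\lambda^N<\sigma\le\lambda^{N-1}$. Call $j\in\{0,\dots,N-1\}$ \emph{exceptional} for $z\in Z$ unless $\delta^{-1}\lambda^{2j}\le1$ and $z$ satisfies the hypotheses of Lemma~\ref{Lem_step} with $r=\lambda^j$. Since $\NN_z$ is monotone and bounded, each $z$ has at most $Q=Q(Y',\lambda,\delta)$ exceptional indices. So $Z$ is the union of at most $(N+1)^Q$ classes, within each of which the exceptional indices agree.

Fix a class, and a subset of it of diameter at most $\lambda^j$. If $j$ is not exceptional, a maximal $\frac12\lambda^{j+1}$-separated set divides this subset into at most $C_1\lambda^{2-n}$ pieces of diameter at most $\lambda^{j+1}$. If $j$ is exceptional, then $C_2(\lambda)$ pieces suffice by (K6). By induction, $Z$ is the union of at most
\[ (N+1)^QC_2^Q\,(C_1\lambda^{2-n})^N\le C\sigma^{2-n-\eta} \]
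sets of diameter less than $\sigma$. Each of them lies in $P^*(z;\sigma)$ for any of its points $z$. \qed

\section{Proof of Theorem~\ref{Thm_main}}

\subsection{Facts about \texorpdfstring{$\IF$}{F}-convergence}
We use the following results of \cite{Bam23}, in the numbering of the arXiv version. They hold without a non-collapsing assumption on the sequence.

\begin{enumerate}[label=(F\arabic*),leftmargin=3em]
\item Every $x\in\XX$ is a limit, within $\CF$, of points $z_i$. The flows pointed at $z_i$ then $\IF$-converge to the past of $x$, equipped with $\nu_x$. Along a subsequence the convergence is time-wise at almost every time $s$. At such a time the slices lie in a common metric space, in which $\nu_{z_i;s}\to\nu_{x;s}$ in the $W_1$-sense. Points that converge in that space converge within $\CF$ (Section~6).

\item Suppose that $z_i\to x\in\XX_t$, $t<0$, that $\liminf\rrm(z_i)>r$, and that the $r$-balls around $z_i$ have volume bounded from below. Then $x$ lies in the open set $\RR^*\subset\RR$ on which the metrics and heat kernels converge smoothly. The ball $B(x,r)$ is relatively compact in $\RR^*_t$, and its worldlines exist in $\RR^*$ on $(t-r^2,t+T^*)$ for some $T^*\in(0,r^2]$. If $T^*<\min\{r^2,|t|\}$, then $K_{x_\infty}\to0$ along them as time increases to $t+T^*$ (9.30, 9.31, 9.58).

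\item The inclusion $(\RR_t,g_t)\to(\XX_t,d_t)$ is a local isometry. On $\RR$, the measure $\nu_x$ has a positive density $K_x$ that solves the conjugate heat equation. For $x\in\RR_t$, the measures $\nu_{x;s}$ converge weakly in $\RR$ to $\delta_x$ as $s\nearrow t$ (9.12, 9.17).

\item Heat flows on $\XX$ preserve Lipschitz bounds, and make bounded functions continuous. For $x,x'\in\XX_t$, $t<0$, there are $t_j\searrow t$ and $x_j,x_j'\in\XX_{t_j}$ with $\nu_{x_j;t}\to\delta_x$, $\nu_{x_j';t}\to\delta_{x'}$ and $d_{t_j}(x_j,x_j')\to d_t(x,x')$ (Section~3, 4.40).
\end{enumerate}

\subsection{The size of the singular set}
Call a set \emph{bounded} if it lies in $P^*(o_i;A,-T)$, or in $P^*(x_\infty;A,-T)$, for fixed $A<\infty$ and $T<T_\infty$. By \eqref{eq_noncollapse} and (K4), on a bounded set the entropy at a definite scale is bounded from below. So Theorem~\ref{Thm_cover} and (K6) give, for small $\sigma$:
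\begin{equation}\label{eq_bad}
\parbox{0.85\textwidth}{The part of $\{\rrm<\sigma\}$ in a bounded set is covered by $C\sigma^{2-n-\eta}$ balls $P^*(\cdot\,;\sigma)$. Each of its time-slices has volume at most $C\sigma^{2-\eta}$.}
\end{equation}

Pass to a subsequence as in (F1). If $z_i\to x$ and $z_i'\to x'$, then small distances $d^*(z_i,z_i')$ converge to $d^*(x,x')$. The functions $\NN_z(\tau)$ are equicontinuous by (K4), and bounded sets are totally bounded by (K6). So along a further subsequence $\NN_{z_i}(\tau)\to\NN_x(\tau)$ whenever $z_i\to x$, for a continuous function $\NN$ on $\XX$. Put
\[ \RR^\circ=\{x\in\XX_{<0}:\ \NN_x(\tau)>-\eps_0\text{ for some }\tau\}. \]
Let $z_i\to x\in\XX_{<0}$. By (K7) and Lemma~\ref{Lem_flat}(b), $\liminf\rrm(z_i)>0$ if $x\in\RR^\circ$, and $\rrm(z_i)\to0$ otherwise. In particular $\RR^\circ\subset\RR^*\subset\RR$, by (F2).

Take a finite $10\sigma$-separated set in a bounded part of $\XX_{<0}\setminus\RR^\circ$. For large $i$, the approximating points have $\rrm<\sigma$, and no two of them lie in the same ball of \eqref{eq_bad}. So there are at most $C\sigma^{2-n-\eta}$ of them. This proves (a).

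\subsection{Smooth convergence}
Let $s$ be a time of time-wise convergence, before the time of $x$, and let $Z\subset\XX_s\setminus\RR^\circ$ be compact. Fix $\sigma>0$. In the common metric space, some open neighborhood of $Z$ meets $M_i$ only in $\{\rrm<\sigma\}$ for large $i$. Otherwise points with $\rrm\ge\sigma$ would converge to a point of $Z$. So \eqref{eq_bad} and (K5) give $\nu_{x;s}(Z)\le C\sigma^{2-\eta}$. Therefore
\begin{equation}\label{eq_full}
\nu_{x;s}(\RR^\circ_s)=1\qquad\text{for almost every }s.
\end{equation}
The kernels converge smoothly on $\RR^\circ$, and $\av{f^2}$ is bounded. So for these $s$, with $f_x$ the potential of $K_x$,
\begin{equation}\label{eq_Nlimit}
\NN_x(\tau)=\int_{\RR_s}f_x\,d\nu_{x;s}-\frac n2,
\end{equation}
and $\int f_x^2\,d\nu_{x;s}$ stays bounded as $\tau\to0$.

Now let $x\in\RR$. By (F3) and the maximum principle, $K_x$ is at least the Dirichlet heat kernel of a small product neighborhood of $x$. After rescaling at $x$, the latter converges to the Gaussian, which has mass one. So the rescalings of $K_x$ converge to the Gaussian as well, and \eqref{eq_Nlimit} gives $\NN_x(\tau)\to0$ as $\tau\to0$. Thus
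\begin{equation}\label{eq_RR}
\RR=\RR^\circ=\{x\in\XX_{<0}:\ \lim_{\tau\to0}\NN_x(\tau)=0\}.
\end{equation}
We could have started from any subsequence. Hence $\liminf\rrm(z_i)>0$ along the original sequence whenever $z_i\to x\in\RR$. By (F2) this proves (b).

\begin{Lemma}\label{Lem_length}
For every $t<0$, the restriction of $d_t$ to $\RR_t$ is the length metric of $g_t$.
\end{Lemma}

\begin{proof}
By (F3), $d_t$ is at most the length metric. For the converse, let $\varphi$ be a bounded function on $\RR_t$ with $d_t$-bounded support and $|\nabla\varphi|\le1$. It suffices to show that $\varphi$ is $1$-Lipschitz for $d_t$, since we may take $\varphi=(A-d_{g_t}(x,\cdot))_+$.

Let $\chi:\IR\to[0,1]$ be smooth, equal to $0$ below $-\eps_0/2$ and to $1$ above $-\eps_0/4$. Put $\varphi_\sigma=\varphi\,\chi(\NN_{\cdot}(\sigma^2))$. Its support is compact in $\RR_t$. Indeed, by (F2) and (K7) each point of the support has a relatively compact ball of definite radius and volume, while bounded sets have finite volume by (K6). By (K4), Lemma~\ref{Lem_flat}(b) and \eqref{eq_bad},
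\[ \int_{\RR_t}(|\nabla\varphi_\sigma|-1)_+\,dg_t\le C\sigma^{-1}\sigma^{2-\eta}. \]
Transplant $\varphi_\sigma$ to $M_i$ and let $\phi_i$ be its caloric extension. Since $\square|\nabla\phi_i|\le0$, (K5) gives $|\nabla\phi_i|\le1+C\sigma^{1-\eta}+o(1)$ on bounded subsets of any fixed later time-slice. Let $i\to\infty$ at a time of time-wise convergence, and then let $\sigma\to0$. We find that the heat flow on $\XX$ of $\varphi$, extended by zero, is $1$-Lipschitz at almost every later time. By (F4) it is $1$-Lipschitz at all later times, and $|\varphi(x)-\varphi(x')|\le d_t(x,x')$ for $x,x'\in\RR_t$.
\end{proof}

\subsection{Tangent flows}
Let $\XX'$ be a tangent flow at $x$, and let $z_i\to x$. By (F1) and a diagonal argument, $\XX'$ is the $\IF$-limit of a slow blow-up of a subsequence of the flows at $z_i$. This blow-up is selfsimilar, with $W=\lim_{\tau\to0}\NN_x(\tau)$. So everything proved above applies to $\XX'$. Write $\RR'$ for its regular part and $x'$ for its basepoint.

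If $x\in\RR$, then $W=0$ by \eqref{eq_RR}, and $\XX'$ is Euclidean by Lemma~\ref{Lem_flat}. Conversely, if $\XX'$ is Euclidean, then $W=0$ by \eqref{eq_Nlimit} applied to $\XX'$. So $x\in\RR$ if $x\in\XX_{<0}$.

By Lemma~\ref{Lem_basic}(b) and smooth convergence, $S=0$ on $\RR'$. This is the soliton equation. Together with the conjugate heat equation it gives $\partial_tf=|\nabla f|^2$. It remains to construct the dilations.

On the smooth flows, consider $V=\tau\partial_t-\nabla h$, where $\tau=-t$ and $h$ is given by Proposition~\ref{Prop_h}. Its tensor is $E=\tau S-\nabla^2e$, which tends to zero in $L^2$. On $\RR'$ the field converges to $V=\tau(\partial_t-\nabla f)$, which satisfies $Vf=0$ and $\mathcal L_Vg=-g$.

Consider a trajectory of $V$ over a bounded parameter interval. By Proposition~\ref{Prop_invariance} and (K7), $\liminf\rrm$ is bounded from below along it. Since $f$ is constant along it, $K_{x'}$ is bounded from below. So its points are visible, and its speed is bounded by Lemma~\ref{Lem_change}(b). By (F2), it can be continued in both directions. Thus $V$ generates a group $\Phi_a$ of diffeomorphisms of $\RR'$, which multiply time and $g$ by $e^{-a}$ and preserve $f$.

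These maps preserve $\nu_{x'}$ on $\RR'$. So \eqref{eq_full} holds for $x'$ at every time. By full support, $\RR'_t$ is dense in $\XX'_t$ for every $t<0$. By the reproduction formula and (F4), every conjugate heat kernel gives full measure to $\RR'$ at every earlier time. By Lemma~\ref{Lem_length}, $\Phi_a$ extends to a group of bijections of $\XX'_{<0}$ that multiply distances by $e^{-a/2}$.

Finally, let $\varphi\in C_c^\infty(\RR'_s)$. Transplant it to the smooth flows and integrate \eqref{eq_var2} in $\zeta$ against the conjugate heat kernel of the basepoint. The right-hand side tends to zero by the reproduction formula. The middle expression in \eqref{eq_var} converges smoothly for $\zeta\in\RR'$, so its limit vanishes. Hence $\int\varphi\circ\Phi_{-a}\,d\nu_{\Phi_a\zeta;e^{-a}s}$ has vanishing derivative at $a=0$, for all $\zeta$, $s$ and $\varphi$. By the group law,
\[ (\Phi_a)_*\nu_{\zeta;s}=\nu_{\Phi_a\zeta;e^{-a}s} \]
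for $\zeta\in\RR'$, and by continuity for all $\zeta\in\XX'_{<0}$. So $\XX'$ is a metric soliton, which proves (c). \qed

\end{document}
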